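\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cro}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\px}{\partial_x}

\begin{document}

\title[Generic dispersive Burgers equations]{On rigidity and blow-up for generic dispersive perturbations of Burgers' equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\partial_tu+\px(f(u)-p(D)u)=0$, where $p(\xi)$ behaves like $|\xi|^\alpha$ and $0<\alpha<2$. For a Baire generic Schwartz perturbation of any such pair $(p,f)$, we show that a solution of arbitrary size which outruns the linear waves, and radiates in neither time direction, is a solitary wave. It follows that every bounded solution converges to solitary waves along all paths faster than the linear waves, outside a set of times of density zero. It also follows that, for generic small perturbations of the fractional KdV equation, negative energy solutions blow up in finite or infinite time in the whole supercritical range $0<\alpha<\frac12$.
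\end{abstract}

\maketitle

\section{Introduction}

The fractional Korteweg--de Vries equation
\begin{equation}\label{fKdV}
\partial_tu+\px(u^2-|D|^\alpha u)=0,\qquad (t,x)\in\R^2,\quad D=-i\px,
\end{equation}
is the basic model for the competition between the Burgers nonlinearity and dispersion. It is the Benjamin--Ono equation when $\alpha=1$. It is mass critical when $\alpha=\frac12$ and energy critical when $\alpha=\frac13$.

On numerical grounds, Klein and Saut \cite{KS} predicted that solutions are global and decompose into solitary waves and radiation when $\alpha>\frac12$, and that large solutions blow up when $\alpha\le\frac12$. Molinet, Pilod and Vento proved global well-posedness for $\alpha>\frac67$ in \cite{MPV1}, and for $\alpha>\frac23$ in \cite{MPV2}, for a general class of symbols. (Their sign convention is obtained by changing $u$ into $-u$.) We address the predictions on the behavior of large solutions.

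Both predictions meet the same obstacle. There might be localized solutions which are not traveling waves and never radiate, such as breathers. Martel and Merle \cite{MM1} introduced Liouville theorems to exclude them near a soliton; see \cite{KM,KMR} for nonlocal equations and \cite{Fr} for multi-solitons. Far from solitons, the resolution into solitary waves is known for integrable equations, by Eckhaus and Schuur \cite{ES} for KdV and by Gassot, G\'erard and Miller \cite{GGM} for Benjamin--Ono. Virial identities exclude some breathers \cite{MP}. For the radial critical wave equation, the classification of non-radiating solutions is the core of the work of Duyckaerts, Kenig and Merle \cite{DKM}.

One expects the obstacle to disappear for generic equations; see the conjecture in Komech's survey \cite{Ko}. Results in this direction concern the non-persistence of given periodic or quasiperiodic solutions \cite{Si,De,BMW} and small Klein--Gordon breathers \cite{GGSZ}. Here we prove a generic Liouville theorem with no assumption on the size or on the time dependence of the solution. We work with the class
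\begin{equation}\label{eq}
\partial_tu+\px\big(f(u)-p(D)u\big)=0,\qquad \omega(\xi):=\xi p(\xi),
\end{equation}
where $u$ is real valued, and we fix a reference pair $(p_0,f_0)$.

\begin{hypothesis}\label{hyp}
The symbol $p_0$ is real, even, continuous, and smooth on $\R\setminus\{0\}$. There are $0<\alpha<2$ and $0<\gamma<1$ such that, for all $j\ge0$,
\[
|p_0^{(j)}(\xi)|\le C_j|\xi|^{\gamma-j}\quad(0<|\xi|\le1),\qquad
\partial_\xi^j(p_0(\xi)-\xi^\alpha)=o(\xi^{\alpha-j})\quad(\xi\to+\infty).
\]
The function $f_0:\R\to\R$ is smooth and $f_0(0)=f_0'(0)=0$.
\end{hypothesis}

\begin{remark}
This covers \eqref{fKdV}. After a change of frame and a rescaling, it also covers the Intermediate Long Wave equation and the Whitham equation with surface tension.
\end{remark}

Let $\mathcal X$ be the set of real pairs $(p,f)$ such that $p-p_0$ and $f-f_0$ are Schwartz functions, $p$ is even, and $p(0)=f(0)=f'(0)=0$. With the Schwartz topology, $\mathcal X$ is a complete metric space. The largest group velocity of the linear waves is
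\[
c_*=c_*(p)=\sup_\xi(-\omega'(\xi))\in[0,\infty).
\]
It equals $0$ for \eqref{fKdV}. A \emph{bounded solution} on an interval $I$ is a distributional solution $u\in L^\infty(I;H^\sigma(\R))$, for some $\sigma$ such that
\begin{equation}\label{sigma}
\sigma>\tfrac32-\alpha\qquad\text{and}\qquad\sigma\ge\tfrac\alpha2 .
\end{equation}
In particular $\sigma>\frac12$. A \emph{solitary wave} is a bounded solution $Q(x-ct)$, possibly zero. A bounded solution on $\R$ is \emph{non-radiating} if, for some $\beta>c_*$,
\begin{equation}\label{nonrad}
\lim_{t\to-\infty}\|u(t)\|_{L^2(x>\beta t)}=0=\lim_{t\to+\infty}\|u(t)\|_{L^2(x<\beta t)} .
\end{equation}

\begin{theorem}\label{thm1}
Under Hypothesis \ref{hyp}, there is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that, for $(p,f)\in\mathcal G$, every non-radiating solution of \eqref{eq} is a solitary wave.
\end{theorem}

\begin{remark}
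Hence a generic equation has no breather moving faster than $c_*$. Moreover, no collision of solitary waves with speeds larger than $c_*$ is elastic, whatever their number and sizes. For quartic KdV, inelasticity was proved in \cite{MM2} for two solitons of very different sizes. The Benjamin--Ono multi-solitons show that one cannot take $\mathcal G=\mathcal X$.
\end{remark}

The first consequence is a form of soliton resolution.

\begin{theorem}\label{thm2}
Let $(p,f)\in\mathcal G$, let $u$ be a bounded solution on $[0,\infty)$, and let $\beta>c_*$.

\noindent\textup{(i)} Let $X$ be a Lipschitz function with $\dot X\ge\beta$. There is a set of times of density one in which every sequence $t_n\to\infty$ has a subsequence such that
\[
u(t_n+t,X(t_n)+x)\to Q(x-ct)\quad\text{locally uniformly on }\R^2,
\]
where the limit is a solitary wave with $c\ge\beta$.

\noindent\textup{(ii)} Suppose that $\|u(t)\|_{L^2(x>\beta t)}$ does not tend to $0$, and let $c_*<\beta'<\beta$. Then there are $t_n\to\infty$ and $x_n\in\R$ such that $u(t_n+t,x_n+x)$ converges locally uniformly to a nonzero solitary wave with speed at least $\beta'$.
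\end{theorem}

The second consequence involves the energy $E(u)=\int\big(\frac12u\,p(D)u-F(u)\big)dx$, where $F(u)=\int_0^uf$.

\begin{theorem}\label{thm3}
Let $p_0=|\xi|^\alpha$ with $0<\alpha<\frac12$, let $f_0=u^2$, and let $M_0>0$. There is a neighborhood $\mathcal U$ of $(p_0,f_0)$ in $\mathcal X$ with the following property. If $(p,f)\in\mathcal U\cap\mathcal G$ and $u_0\in H^2(\R)$ satisfies $\|u_0\|_{L^2}\le M_0$ and $E(u_0)<0$, then the solution with datum $u_0$ either has a finite lifespan, or satisfies
\[
\limsup_{t\to+\infty}\|u(t)\|_{H^\sigma}=\infty\qquad\text{for every }\sigma>\tfrac32-\alpha .
\]
\end{theorem}

\begin{remark}
If $\alpha>1$ and $f_0=u^2$, then $\sigma=\frac\alpha2$ is allowed. The conservation laws and the usual compactness method then give a bounded global solution for every finite energy datum. If $\alpha\le1$, boundedness is a genuine assumption in Theorem \ref{thm2}.
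\end{remark}

\begin{remark}
These results do not settle the predictions of \cite{KS} for \eqref{fKdV} itself, since we cannot decide whether a given pair lies in $\mathcal G$. We obtain no information on structures slower than $c_*$, and Theorem \ref{thm3} does not distinguish between finite and infinite time blow-up.
\end{remark}

Let us describe the proof. We first show that the high frequencies of a non-radiating solution decay rapidly in space, which forces the solution to be smooth. This step goes back to Kato \cite{Ka} and Laurent and Martel \cite{LM} for local equations. We need a version which tolerates a nonsmooth symbol, weak dispersion and a small rough forcing.

We then design a perturbation which forces radiation. If $u$ is not a traveling wave, two of its level curves have different speeds, so that one of them crosses a translate of the other by some $h$. A narrow bump in $f$ creates a thin layer along each level curve. A term $\cos(h\xi)$ in $p$ copies these layers at distance $h$. A layer does not radiate, but the product of two crossing layers is a source concentrated at a point of space-time, and such a source does. This is modeled on the creation of singularities in semilinear hyperbolic systems found by Rauch and Reed \cite{RR}. The emitted wave is tiny, but it is too large to be cancelled by a smooth solution. Baire's theorem concludes.

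Section \ref{s2} contains the notation and a monotonicity formula. Section \ref{s3} treats non-radiating solutions, and Section \ref{s4} the perturbed equation. Theorem \ref{thm1} is proved in Section \ref{s5}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{s6}.

\section{Notation and preliminary estimates}\label{s2}

\subsection{Notation}
We write $\|\cdot\|$ for the $L^2(\R)$ norm, $\cro{u,v}=\int uv\,dx$ and $\cro x=(1+x^2)^{1/2}$. Fix an even function $\eta\in C_c^\infty([-2,2])$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. Set $P_{\le N}=\eta(D/N)$, $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$.

Equation \eqref{eq} is invariant under $(t,x)\mapsto(-t,-x)$. A bounded solution is uniformly continuous in time with values in $L^2$, and uniformly H\"older continuous in $(t,x)$. Hence a bounded sequence of solutions has a subsequence which converges locally uniformly to a solution. Since $\sigma>\frac12$ and $\sigma\ge\frac\alpha2$, the weighted $L^2$ identities below, and the conservation of $\|u\|$, are justified by mollification.

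We call a family of equations \emph{$m$-uniform} if it consists of pairs $(p+q,f+g)\in\mathcal X$ such that:
\begin{itemize}
\item $(p,f)$ stays in a bounded subset of $\mathcal X$;
\item $q=0$ on $[-2,2]$, and $\|\cro x^j\mathcal F^{-1}(\xi q)\|_{L^1}$ is bounded for each $j$;
\item $g$ vanishes on a fixed neighborhood of $0$ and is bounded in $C^m$.
\end{itemize}
Unless stated otherwise, the constants in Sections \ref{s2} and \ref{s3} depend on the bound for $u$, and are uniform over $2$-uniform families for which $\beta-c_*$ is bounded below.

\subsection{Monotonicity}
For $n>0$ let $\phi_n(x)=\int_{-\infty}^x\cro y^{-1-n}dy$. Let $\omega_\mu=(1-\eta(\xi/\mu))\omega$ for $0<\mu\le1$, and $\omega_0=\omega$. The next lemma is in the spirit of \cite{KM,KMR}.

\begin{lemma}\label{comm}
Let $\varphi(x)=\phi_n((x-y)/L)$ with $L\ge1$. Then
\[
2\cro{\varphi z,i\omega_\mu(D)z}\le(c_*+Ce)\int\varphi_xz^2 .
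\]
Here $e=L^{-\gamma/2}$ if $\mu=0$ and $n=\frac\gamma2$, and $e=\mu^\gamma+(\mu L)^{-2}$ if $n\ge2$ and $\mu L\ge1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the convolution kernel of $i\omega_\mu(D)$ and $\psi=\sqrt{\varphi_x}$. The left side is the quadratic form of
\[
[\varphi,i\omega_\mu(D)]=-\psi\,\omega_\mu'(D)\,\psi+R,
\]
where $R$ has kernel $r(x,x')\Gamma(x-x')$ and $r=\varphi(x)-\varphi(x')-(x-x')\psi(x)\psi(x')$. We have $-\omega_\mu'\le c_*+C\mu^\gamma$. We claim that, with $d=x-x'$,
\[
|r(x,x')|\le C\psi(x)\psi(x')\,|d|\,|d/L|^2\cro{d/L}^{n-2}.
\]
By scaling take $L=1$ and $y=0$. For $|d|\le1$ this is Taylor's formula. For $|d|\ge1$, either $\cro x,\cro{x'}\le4|d|$ and the right side is bounded below, or $\psi$ varies by a bounded factor between $x$ and $x'$. The claim follows in both cases.

Apart from the contribution of $q$, which has bounded moments, Hypothesis \ref{hyp} gives $|\Gamma(d)|\lesssim|d|^{-2-\alpha}$ for $|d|\le1$, and $|\Gamma(d)|\le C_j|d|^{-2-\gamma}\cro{\mu d}^{-j}$ for $|d|\ge1$. As $\alpha<2$, Young's inequality yields $|\cro{Rz,z}|\le Ce\|\psi z\|^2$.
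\end{proof}

Suppose that $\ell$ is smooth and that
\[
z_t+\px\big(f(\ell+z)-f(\ell)\big)=i\omega_\mu(D)z ,
\]
with $z$ and $\ell$ bounded in $H^\sigma$. We have
\[
z\px\big(f(\ell+z)-f(\ell)\big)=\px\int_0^zsf'(\ell+s)\,ds+O(|\ell_x|z^2).
\]
Allowing $y$, $L$ and $\mu$ to depend on time, Lemma \ref{comm} therefore gives
\begin{equation}\label{mono0}
\frac d{dt}\int\varphi z^2\le\int\Big(\varphi_t+\big(c_*+C(e+|\ell|+|z|)\big)\varphi_x\Big)z^2+C\|\ell_x\|_{L^\infty}\int\varphi z^2 .
\end{equation}
Take $\ell=0$, $\mu=0$ and $n=\frac\gamma2$. For any $\beta_1>c_*$ and a large constant $L$, bounded solutions satisfy
\begin{equation}\label{mono}
\frac d{dt}\int\varphi u^2\le\int\big(\beta_1-\dot y+C|u|\big)\varphi_xu^2 .
\end{equation}
If $\dot y=V$ is large, the right side is nonpositive. Hence, for $t'\le t$ and $r\ge1$,
\begin{equation}\label{speed}
\int_{x>y+V(t-t')+r}u(t)^2\le C\int_{x>y}u(t')^2+Cr^{-\gamma/2}.
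\end{equation}

\section{Estimates for a non-radiating solution}\label{s3}

\subsection{Decay}
Let $\mathcal N(\beta,\sigma,M)$ be the set of solutions on $\R$ such that $\|u\|_{L^\infty H^\sigma}\le M$ and, for all $r\ge1$,
\begin{equation}\label{class}
\sup_{t\le1}\int_{x>\beta t+r}u(t)^2\le Mr^{-\gamma/2},\qquad
\sup_{t\ge-1}\int_{x<\beta t-r}u(t)^2\le Mr^{-\gamma/2}.
\end{equation}

\begin{lemma}\label{inclass}
A bounded solution satisfying \eqref{nonrad} lies in $\mathcal N(\beta,\sigma,M)$ for some $M$.
\end{lemma}

\begin{proof}
Choose $c_*<\beta_1<\beta_2<\beta$. By \eqref{nonrad} and the continuity properties of $u$, there is $R$ such that $C|u(s,x)|\le\beta_2-\beta_1$ whenever $s\le1$ and $x\ge\beta s+R$. For $t\le1$ and $r\ge2R$, use \eqref{mono} with $y(s)=\beta t+r+\beta_2(s-t)$, $s\le t$. Since $y(s)-\beta s=r+(\beta-\beta_2)(t-s)$, the right side of \eqref{mono} is at most $C(r+t-s)^{-1-\gamma/2}$. Moreover $\int\varphi u(s)^2\to0$ as $s\to-\infty$. Integration gives the first bound in \eqref{class}, and the second follows by symmetry.
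\end{proof}

The solution itself need not decay rapidly, because $p$ may be singular at the origin. Its high frequencies do.

\begin{proposition}\label{decay}
Let $\beta>c_*$ and $u\in\mathcal N(\beta,\sigma,M)$. Then for every $j$,
\[
\sup_{|t|\le1}\|\cro x^jP_{>1}u(t)\|\le C_j .
\]
\end{proposition}

\begin{proof}
Fix $|t_0|\le1$, $n\ge2$, $\beta_2\in(c_*,\beta)$ and exponents with $\max(\frac23,\frac1{1+\gamma})<\theta<\theta'<1$. For $Y$ large and $t\le t_0$, set
\[
T=Y+t_0-t,\qquad\mu=T^{-\theta},\qquad L=T^{\theta'},\qquad y=Y+\beta_2(t-t_0).
\]
For $S$ large, let $\ell$ solve
\[
\ell_t+\px f(\ell)=i\omega_\mu(D)\ell+i(\omega-\omega_\mu)(D)u,\qquad\ell(-S)=0 .
\]
The source term has $\dot H^j$ norm $O(\mu^{j+1+\gamma})$. As long as $\ell$ is small in $L^\infty$ and $\int\|\ell_x\|_{L^\infty}dt\le1$, the classical energy estimates give
\begin{equation}\label{ell}
\|\px^j\ell(t)\|\le C_jT^{1-\theta(j+1+\gamma)}\le C_jT^{-\theta j}.
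\end{equation}
They involve $f$ only near $0$. Thus $\|\ell\|_{L^\infty}\lesssim T^{-\theta/2}$ and $\|\ell_x\|_{L^\infty}\lesssim T^{-3\theta/2}$. Since $3\theta/2>1$, a continuity argument shows that $\ell$ exists on $[-S,t_0]$ and satisfies \eqref{ell} there, with constants independent of $S$.

The difference $z=u-\ell$ satisfies \eqref{mono0}, with
\[
\varphi_t=-\big(\beta_2+(x-y)\dot L/L\big)\varphi_x,\qquad|\dot L/L|\le1/T .
\]
We have $y-\beta t\gtrsim T$. Fix $c>0$ small. On $|x-y|\le cT$, the function $u$ is small by \eqref{class}, so the first integrand in \eqref{mono0} is nonpositive when $Y$ is large. On $|x-y|\ge cT$ we have $(1+|x-y|/T)\varphi_x\lesssim T^{-1-n(1-\theta')}$. By Gronwall's lemma,
\[
\int_{x>Y}z(t_0)^2\lesssim\int\varphi u(-S)^2+Y^{-n(1-\theta')}.
\]
The first term on the right tends to $0$ as $S\to\infty$, by \eqref{class}. The kernel of $P_{\le1}$ decays rapidly, and $\|P_{>1}\ell(t_0)\|\le C_jY^{-\theta j}$. Hence
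\[
\|P_{>1}u(t_0)\|_{L^2(x>2Y)}\lesssim Y^{-n(1-\theta')/2}.
\]
As $n$ is arbitrary, this gives rapid decay on the right. Symmetry gives it on the left.
\end{proof}

\subsection{Regularity}
High frequencies travel fast, so they cannot remain localized unless they are small.

\begin{proposition}\label{reg}
Let $I$ be a compact interval of positive length and $n\ge1$. Suppose that
\[
u_t+\px(f(u)-p(D)u)=S_1+S_2\quad\text{on }I,
\]
and that, for $t\in I$ and all $j$,
\[
\|u\|_{H^\sigma}+\|S_1\|_{H^n}\le M,\qquad\|\cro x^jP_{>1}u\|\le M_j,\qquad\|S_2\|\le\delta\le1 .
\]
Then
\[
\sup_I\|P_{>N}u\|\le C(N^{-n}+\delta)\qquad\text{for all }N\ge1 .
\]
The constant is independent of $\delta$. It is uniform over $m$-uniform families, for some $m=m(n)$.
\end{proposition}

\begin{proof}
Choose $\rho\in(\max(0,1-\alpha),1)$ with $\rho\le\sigma-\frac12$, so that $u$ is bounded in $C^\rho$. Put
\[
d=\frac{\alpha+\rho-1}4\in\Big(0,\frac\alpha4\Big),\qquad\nu=\frac d{2n},\qquad A(N)=\sup_I\|1_{|D|\ge N}u\| .
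\]
For $N$ large, let $U=P_{\le N^{1-\nu}}u$, $z=u-U$, $b=f'(U)$ and $v=P_Nu=P_Nz$. Write $f(u)=f(U)+bz+O(z^2)$. Moser's inequality gives $\|\px P_Nf(U)\|\lesssim N^{1-m\nu}\le N^{-n}$ for $m$ large. Also
\[
\|[\px P_N,b]z\|\lesssim\|b_x\|_{L^\infty}\|z\|,\qquad\|b_x\|_{L^\infty}+N\|z\|_{L^\infty}\lesssim N^{1-\rho+\nu}\le N^{\alpha-3d}.
\]
Therefore $v_t+bv_x-i\omega(D)v=R$, where
\[
\|R\|+\|b_x\|_{L^\infty}\|v\|\lesssim B:=N^{\alpha-3d}A(N^{1-\nu})+N^{-n}+\delta .
\]
In particular $|\frac d{dt}\|v\||\lesssim B$.

Let $J\subset I$ have length $\tau=\min(1,|I|)N^{2d-\alpha}$, and let $a=\sup_J\|v\|$. Either $a\lesssim\tau B$, or $\tau B\le a$ and $\|v\|\ge a/2$ on $J$. In the second case, integrate over $J$ the identity
\[
\frac d{dt}\int xv^2=-\cro{\omega'(D)v,v}+\int(b+xb_x)v^2+2\int xvR .
\]
We have $\omega'\gtrsim N^\alpha$ on the spectrum of $v$. The decay assumption gives $\|xv\|\le N^d\|v\|+CN^{-n}$. Hence $N^{2d}a^2\lesssim(N^da+N^{-n})a$, that is, $a\lesssim N^{-n}$.

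In both cases,
\[
\sup_I\|P_Nu\|\lesssim N^{-d}A(N^{1-\nu})+N^{-n}+N^{-2d}\delta .
\]
Sum over dyadic frequencies. If $A(N)\lesssim N^{-r}+\delta$ for some $0\le r\le n$, we get the same bound with $r$ replaced by $\min(n,r+\frac d2)$. Starting from $r=0$, finitely many steps give the result.
\end{proof}

Propositions \ref{decay} and \ref{reg} yield the following.

\begin{corollary}\label{smooth}
For each $l$ and $\beta>c_*$, the set $\mathcal N(\beta,\sigma,M)$ is bounded in $L^\infty([-1,1];H^l)$, uniformly over $m$-uniform families with $m\ge m(l)$. Every non-radiating solution lies in $C^\infty(\R;H^\infty)$.
\end{corollary}

\section{Estimates for the perturbed equation}\label{s4}

Let $\pi=(\lambda_1,\lambda_2,h,\tau,\kappa)$, where $\lambda_1,\lambda_2$ are distinct and nonzero, $h,\kappa>0$ and $0<\tau<1$. Put $\Lambda=\{\lambda_1,\lambda_2\}$, $\mathrm d(u)=\operatorname{dist}(u,\Lambda)$ and $u^h(t,x)=u(t,x+h)$. We say that $u$ has a \emph{crossing of type $\pi$} if
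\begin{equation}\label{transv}
\mathrm d(u)+|u_x|\ge\kappa,\qquad\mathrm d(u)+\mathrm d(u^h)+|u_tu^h_x-u_xu^h_t|\ge\kappa
\end{equation}
on $[-\tau,\tau]\times\R$, and if $u(0,x)\in\Lambda$ and $u^h(0,x)\in\Lambda$ for some $x$.

By Corollary \ref{smooth} and \eqref{class}, the property of lying in $\mathcal N(\beta,\sigma,M)$ and having a crossing of type $\pi$ passes to limits along $m$-uniform families, for $m$ large. Indeed, the convergence is locally $C^1$ for $|t|\le1$, and the level sets stay in a compact set.

\begin{proposition}\label{kick}
Fix $(p,f)\in\mathcal X$, $\beta>c_*(p)$, and $\sigma,M,\pi$. Every neighborhood of $(p,f)$ contains a pair for which no solution in $\mathcal N(\beta,\sigma,M)$ has a crossing of type $\pi$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The perturbation}
Choose $A\ge\max(1,\kappa^{-1})$ which bounds $|u_x|$ for $|t|\le1$ and all $u\in\mathcal N(\beta,\sigma,M)$ solving the equation $(p,f)$. Let $\chi\in C_c^\infty(\R\setminus\{0\})$ be even, nonnegative, and positive on $A^{-1}\le|\xi|\le A$. Define $G$ by $\widehat G=\chi$. Fix $r_0>0$ much smaller than $|\lambda_1|$, $|\lambda_2|$ and $|\lambda_1-\lambda_2|$. For large integers $m$ and $k$, set $\eps=k^{-m}$ and
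\begin{equation}\label{pert}
g(u)=\eps^3\sum_{\lambda\in\Lambda}\eta\Big(\frac{u-\lambda}{r_0}\Big)G\big(k(u-\lambda)\big),\qquad
q(\xi)=2\eps^2\chi(\xi/k)\cos(h\xi).
\end{equation}
As $m\to\infty$, $(q,g)$ tends to $0$ in the Schwartz topology, uniformly in $k\ge2$. For fixed $m$ and large $k$, the pairs $(p+q,f+g)$ form an $m$-uniform family, and $c_*(p+q)\to c_*(p)$.

We fix $m$ large and suppose that, for infinitely many $k$, the equation $(p+q,f+g)$ has a solution $u\in\mathcal N(\beta,\sigma,M)$ with a crossing of type $\pi$. It suffices to reach a contradiction.

All functions now depend on $k$, implicit constants do not, and we extract subsequences freely. We work on an interval $I=[-\tau_1,\tau_1]\subset[-\tau,\tau]$, small but independent of $k$. We write $Z=\OO(\eps^r)$ if, for any given $l$ and $\vartheta>0$,
\[
\|Z\|_{L^\infty(I;H^l)}\lesssim\eps^{r-\vartheta}\qquad\text{provided }m\ge m(l,\vartheta).
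\]
Only finitely many pairs $(l,\vartheta)$ will be needed. This notation ignores any power of $k$ which does not depend on $m$. Set
\[
\mathcal E(u)=u_t+\px\big(f(u)-(p+q)(D)u\big).
\]
By Corollary \ref{smooth}, $\mathcal E(u)=-\px g(u)=\OO(\eps^3)$.

\subsection{The smooth part}

\begin{lemma}\label{approx}
Suppose that $\tilde u$ is bounded in $L^\infty(I;H^l)$ for $m\ge m(l)$, that $\cro x^jP_{>1}\tilde u$ is bounded in $L^\infty(I;L^2)$ for every $j$, and that $\mathcal E(\tilde u)=\OO(\eps^r)$ with $r>0$. If $\tau_1$ is small in terms of the $H^2$ bound, then $\tilde u=U+\OO(\eps^r)$, where $U$ solves the equation $(p,f)$ and is bounded in $C^\infty(I;H^\infty)$.
\end{lemma}

\begin{proof}
Let $\delta=\eps^r+\|\mathcal E(\tilde u)\|_{L^\infty L^2}$. Proposition \ref{reg} applies to $(p+q,f)$ for every $n$, so that $\|P_{>N}\tilde u\|\le C_n(N^{-n}+\delta)$. Choose $n_k\to\infty$ so slowly that $C_{n_k}\le\log k$, and let $N_k=\delta^{-1/n_k}$. Then $U_0=P_{\le N_k}\tilde u(0)$ is bounded in every $H^l$, and $\|\tilde u(0)-U_0\|\le2\delta\log k$.

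Let $U$ be the classical solution of the equation $(p,f)$ with datum $U_0$. Then $\mathcal E(U)=-\px q(D)U=O(k^{-\infty})$. Both $U$ and $\tilde u$ are uniformly Lipschitz, so the $L^2$ estimate for their difference gives $\|\tilde u-U\|\lesssim\delta\log k$. We conclude by interpolation.
\end{proof}

We thus write $u=U+\OO(\eps^3)$. Both functions converge to a solution of the equation $(p,f)$ which lies in $\mathcal N(\beta,\sigma,M)$ and has a crossing of type $\pi$. By \eqref{transv}, the set $\{U\in\Lambda\}$ consists of finitely many disjoint graphs $x=X_a(t)$, $t\in I$. They converge with all their derivatives, and the limits are disjoint. The slopes $\mu_a(t)=U_x(t,X_a(t))$ have limits with modulus in $[A^{-1},A]$.

After shrinking $I$, the second inequality in \eqref{transv} shows that each function $X_a-X_{a'}\mp h$ is of one of two kinds. Either it stays away from $0$, or its derivative stays away from $0$ and it vanishes at a single time, which tends to $0$. We label the triples $(a,a',\pm)$ of the second kind by an index $j$, and denote by $(t_j,x_j)$ the point where $x=X_a(t)=X_{a'}(t)\pm h$. There is at least one such triple.

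Let $j=0$ be a triple for which $\lim x_j$ is largest. If $(a,a',-)$ is in the list, then so is $(a',a,+)$, at a position larger by $h$. Hence only the sign $+$ occurs at the largest position, and that position determines $a$ and $a'$. Therefore
\begin{equation}\label{apart}
\lim(x_j-x_0)\ne0\qquad\text{for }j\ne0 .
\end{equation}

\subsection{Layers along a curve}
Let $b=f'(U)$ and
\[
\mathcal L_0z=z_t+\px\big(bz-p(D)z\big),\qquad\mathcal Lz=\mathcal L_0z-\px q(D)z .
\]
Let $X$ be one of the curves $X_a$, $X_a\pm h$, and let $\mathsf T=\partial_t+\dot X\px$. Note that $\mathsf T$ depends only on $a$ and commutes with Fourier multipliers in $x$.

A function $B$ is \emph{conormal to $X$ of size $\eps^r$} if $\cro x^i\mathsf T^jB=\OO(\eps^r)$ for all $i,j$, with $m(l,\vartheta)$ independent of $i$ and $j$. It is a \emph{layer along $X$ with profile $\Phi$} if
\[
B=\Phi\big(t,k(x-X(t))\big),
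\]
where $\Phi$ is bounded in $C^\infty(I;\mathcal S(\R))$, and its Fourier transform in the second variable is $O(k^{-\infty})$, with all its derivatives, on a fixed neighborhood of $0$. Layers are conormal of size $1$. By Taylor's formula, the product of a layer by a function with uniformly bounded derivatives is a layer.

\begin{lemma}\label{solve}
\textup{(i)} Let $B$ be conormal to $X$ of size $\eps^r$, with $r>0$, and let $n\ge1$. There is $z$, conormal to $X$ of size $\eps^r$, such that $\mathcal Lz-\px B$ is bounded in $L^\infty(I;H^n)$.

\noindent\textup{(ii)} Let $B$ be a layer along $X$ with profile $\Phi$. There is $z$ such that $\mathcal L_0z-\px B=\OO(\eps^{10})$ and $k^\alpha z$ is a layer along $X$ with profile $-|D|^{-\alpha}\Phi+o(1)$.
\end{lemma}

\begin{proof}
Fix $N_0$ such that $p+q\gtrsim|\xi|^\alpha$ for $|\xi|\ge N_0$. Set $P=(p+q)(D)$ and
\[
\mathcal R=P^{-1}P_{>N_0},\qquad\mathcal Az=\mathcal R\big(\px^{-1}\mathsf Tz+(b-\dot X)z\big),\qquad z=-\sum_{i<J}\mathcal A^i\mathcal RB .
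\]
Then $z-\mathcal Az=-\mathcal RB+\mathcal A^J\mathcal RB$. Applying $-\px P$, we obtain
\[
\mathcal Lz-\px B=P_{\le N_0}\Big(\mathsf Tz+\px\big((b-\dot X)z-B\big)\Big)-\px P\mathcal A^J\mathcal RB .
\]
All derivatives of the symbol of $\mathcal R$ are $O(\cro\xi^{-\alpha})$, uniformly in $k$. Thus $\mathcal A$ gains $\alpha$ derivatives in polynomially weighted Sobolev spaces, at the cost of one factor $\mathsf T$. Taking $J$ large proves (i).

For (ii), use the same formulas with $q=0$. The operators $k^\alpha\mathcal R$ and $k^\alpha\mathcal A$ map layers to layers, and $P_{\le N_0}$ maps them to $O(k^{-\infty})$. The symbol $k^\alpha/p(k\xi)$ tends to $|\xi|^{-\alpha}$. It suffices to take $J\alpha\ge10m$.
\end{proof}

\subsection{Reduction to point sources}
By Taylor expansion near each curve, up to $O(k^{-\infty})$ we have
\[
g(U)=\eps^3\sum_aG_a,\qquad g'(U)=\eps^3k\sum_a\widetilde G_a,
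\]
where $G_a$ and $\widetilde G_a$ are layers along $X_a$ with profiles $G(\mu_ay)+o(1)$ and $G'(\mu_ay)+o(1)$. Lemma \ref{solve} (ii) provides $v_a$ and $v_a^\pm$ which solve, up to $\OO(\eps^{10})$,
\[
\mathcal L_0v_a=-\eps^3\px G_a,\qquad\mathcal L_0v_a^\pm=\eps^2\px\big(\chi(D/k)v_a\big)(\cdot\mp h).
\]
Here $\eps^{-3}k^\alpha v_a$ is a layer along $X_a$, and $\eps^{-5}k^{2\alpha}v_a^\pm$ is a layer along $X_a\pm h$ with profile $-H_a+o(1)$, where
\[
H_a=|D|^{-2\alpha}\chi(D)\big[G(\mu_a\,\cdot)\big].
\]
Let $v'=\sum_a(v_a^++v_a^-)$, $v=\sum_av_a+v'$ and $\tilde u=u-v$. Then
\[
\mathcal Lv=-\px g(U)-\px q(D)v'+\OO(\eps^{10}),
\]
and consequently
\begin{equation}\label{tilde}
\mathcal E(\tilde u)=-\px\Big(g(u)-g(U)+f(u)-f(\tilde u)-bv-q(D)v'\Big)+\OO(\eps^{10}).
\end{equation}
Since $u-U$ and $v$ are $\OO(\eps^3)$, the right side is $\OO(\eps^6)$. Lemma \ref{approx} gives $\tilde u=U_1+\OO(\eps^6)$, with $U_1$ a smooth solution of the equation $(p,f)$.

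The function $w=U_1-U$ is $\OO(\eps^3)$ and is bounded in $C^\infty(I;H^\infty)$. By interpolation, all its space-time derivatives are $\OO(\eps^3)$, with $m(l,\vartheta)$ independent of their order. The bracket in \eqref{tilde} equals
\[
g'(U)(w+v)+f''(U)\big(wv+\tfrac12v^2\big)-q(D)v'+\OO(\eps^9).
\]
Expand the sums over the curves. The terms which involve a single index $a$ are conormal to $X_a$ of size $\eps^6$. Among the others, $v_a^\pm v_{a'}^\pm$ is $\OO(\eps^{10})$ for any signs, and products of layers along separated curves are $O(k^{-\infty})$. There remains one term for each triple $j=(a,a',\pm)$, namely
\[
K_j=\big(\eps^3k\widetilde G_a+f''(U)v_a\big)v_{a'}^\pm=\eps^8k^{1-2\alpha}\,\Psi_j\big(k(t-t_j),k(x-x_j)\big).
\]
The two curves are transversal, so $\Psi_j(s,y)$ decays rapidly in $(s,y)$, uniformly in $k$. It converges pointwise to
\begin{equation}\label{Psi}
\Psi_j^\infty(s,y)=-G'\big(\mu_a(y-c_as)\big)\,H_{a'}(y-c_{a'}s).
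\end{equation}
Here $\mu_a$, $H_{a'}$ and $c_a=\dot X_a$ are evaluated at $t=0$ and in the limit, and $c_a\ne c_{a'}$. We have shown that
\[
\mathcal E(\tilde u)=\px\Big(\sum_aB_a-\sum_jK_j\Big)+\OO(\eps^9),
\]
with $B_a$ conormal to $X_a$ of size $\eps^6$.

Let $N=k^{1/(1+\alpha)}$, and fix $n$ such that $N^{-n/2}\le\eps^9$. Let $z_a$ be given by Lemma \ref{solve} (i) for $B_a$, and put $u_1=\tilde u-\sum_az_a$. Since $z_a=\OO(\eps^6)$ and $\tilde u-U=\OO(\eps^3)$, we get
\begin{equation}\label{u1}
\mathcal E(u_1)=-\px\sum_jK_j+S+\OO(\eps^9),\qquad\|S\|_{L^\infty(I;H^n)}\lesssim1 .
\end{equation}
The difference $\zeta=u_1-U_1$ is $\OO(\eps^6)$. Hence $\mathcal L\zeta$ is also given by the right side of \eqref{u1}.

For $|t|\ge\tau_1/2$, the functions $K_j$ are $O(k^{-\infty})$. We apply Proposition \ref{reg} to $u_1$ on these two intervals and obtain, for $m$ large,
\begin{equation}\label{ends}
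\|P_{>\sqrt N}\,\zeta(\pm\tau_1)\|\lesssim\eps^{17/2}.
\end{equation}

\subsection{Point sources radiate}
Let $\widehat\psi_*\in C_c^\infty(\R\setminus\{0\})$, to be chosen. Let $\psi$ be the complex valued solution of the adjoint problem
\[
\psi_t+b\psi_x-i\omega(D)\psi=0,\qquad\psi(t_0,x)=N^{1/2}\psi_*\big(N(x-x_0)\big).
\]
Since $b$ has uniformly bounded derivatives, energy estimates give $\|\psi(t)\|_{H^l}\le C_lN^l$ for every real $l$. In particular $q(D)\px\psi$ and $P_{\le2\sqrt N}\psi$ are $O(k^{-\infty})$, and $|\cro{S,\psi}|\lesssim N^{-n}$. Integrating $\frac d{dt}\cro{\zeta,\psi}=\cro{\mathcal L_0\zeta,\psi}$ over $I$ and using \eqref{ends}, we find
\begin{equation}\label{small}
\Big|\sum_j\int_I\cro{K_j,\psi_x}\,dt\Big|\lesssim\eps^{17/2}.
\end{equation}

We now compute the left side. Set
\[
\psi_j(s,r)=N^{-1/2}\psi(t_j+s/k,\,x_j+r/N).
\]
These functions and their $s$-derivatives are bounded in every $H^l_r$. Since $k=N^{1+\alpha}$, they converge locally, with their $r$-derivatives, to solutions $\psi_j^\infty\in L^\infty_sH^\infty_r$ of $\partial_s\psi=\partial_r|D|^\alpha\psi$. Moreover $\psi_0^\infty(0)=\psi_*$. As $N/k\to0$, dominated convergence gives
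\begin{equation}\label{limit}
\eps^{-8}k^{1+2\alpha}N^{-3/2}\int_I\cro{K_j,\psi_x}\,dt\ \longrightarrow\ \iint\Psi_j^\infty(s,y)\,\partial_r\psi_j^\infty(s,0)\,ds\,dy .
\end{equation}

We claim that $\psi_j^\infty=0$ for $j\ne0$. The operator $\mathsf J=x-x_0+(t-t_0)\omega'(D)$ commutes with $\partial_t-i\omega(D)$. Thus
\[
\big(\partial_t+b\px-i\omega(D)\big)\mathsf J\psi=b\psi+(t-t_0)[b,\omega'(D)]\psi_x .
\]
The commutator term satisfies $\|[b,\omega'(D)]\psi_x\|\lesssim\|\psi\|_{H^\alpha}\lesssim N^\alpha$. Put $\varsigma=N^\alpha(t_j-t_0)$. Since $t_j-t_0\to0$, the energy estimate yields
\[
\|\mathsf J\psi(t_j)\|\lesssim N^{-1}+|t_j-t_0|(1+|\varsigma|)=o(1+|\varsigma|).
\]
In the variable $r$, the operator $\mathsf J(t_j)$ reads $x_j-x_0+r/N+\varsigma N^{-\alpha}\omega'(ND)$. Dividing by $1+|\varsigma|$ and passing to the limit, we obtain
\[
\big(\kappa_1+\kappa_2(1+\alpha)|D|^\alpha\big)\psi_j^\infty(0)=0,\qquad(\kappa_1,\kappa_2)=\lim\frac{(x_j-x_0,\varsigma)}{1+|\varsigma|}.
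\]
By \eqref{apart}, $(\kappa_1,\kappa_2)\ne(0,0)$. The multiplier therefore vanishes on at most two points, and the claim follows.

For $j=0$, the limit in \eqref{limit} is
\[
\frac1{2\pi}\int i\xi\,\widehat\psi_*(\xi)\,\Theta(\xi|\xi|^\alpha)\,d\xi,\qquad\Theta(\lambda)=\iint\Psi_0^\infty(s,y)e^{i\lambda s}\,ds\,dy .
\]
Take $y-c_as$ and $y-c_{a'}s$ as variables in \eqref{Psi}. This gives
\[
\Theta(c_a-c_{a'})=-\frac{\mathcal F[G'(\mu_a\,\cdot)](1)\;\widehat{H_{a'}}(-1)}{|c_a-c_{a'}|}.
\]
This number is nonzero, because $\chi$ is positive at $\pm1$, $\pm1/\mu_a$ and $\pm1/\mu_{a'}$. We can thus choose $\psi_*$ so that the limit for $j=0$ is nonzero. The left side of \eqref{small} is then at least a constant times $\eps^8k^{-1-2\alpha}N^{3/2}$. For $m\ge10$ this contradicts \eqref{small}, and Proposition \ref{kick} is proved.\qed

\section{Proof of Theorem \ref{thm1}}\label{s5}

\subsection{Existence of a crossing}

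\begin{lemma}\label{cross}
Let $u$ be non-radiating and not a solitary wave. Then a time translate of $u$ has a crossing of type $\pi$, for some $\pi$ with rational entries.
\end{lemma}

\begin{proof}
By Corollary \ref{smooth}, $u$ is smooth. By mass conservation, $u(t)\ne0$ for all $t$.

Suppose first that, at each time, $u_t/u_x$ takes a single value $-c(t)$ on the set where $u_x\ne0$. Then $c$ is smooth. The function $Z=u_t+c(t)u_x$ satisfies $Z_x=0$ on the open set $\{u_x\ne0\}\subset\R^2$, and also in the interior of its complement. Hence $Z_x=0$ everywhere, and so $Z=0$. Thus $u=Q(x-\int_0^tc)$, and \eqref{eq} forces $c$ to be constant. This is excluded.

There are therefore points $(t_1,y_1)$ and $(t_1,y_2)$ at which $u_x\ne0$ and the values of $u_t/u_x$ differ. The critical values of $u(t_1,\cdot)$ form a null set, which is closed in $\R\setminus\{0\}$. Moving $y_1$ and $y_2$ slightly, we may assume that the numbers $\lambda_i=u(t_1,y_i)$ are distinct, nonzero, rational regular values.

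On a small compact interval around $t_1$, the set $\{u\in\Lambda\}$ is a finite union of disjoint smooth graphs $X_a$. The distance between the graphs through $y_1$ and $y_2$ is not constant. By Sard's theorem, it takes at some interior time $t_0$ a rational value $h>0$ which is a regular value of every function $X_a-X_{a'}$. The left sides in \eqref{transv} are then positive near $t=t_0$. They are bounded below there, since $u\to0$ at spatial infinity.
\end{proof}

\subsection{The Baire argument}
Let $\beta$ be rational, let $M$ be a positive integer, and let $\pi$ have rational entries. Let $\sigma$ satisfy \eqref{sigma} and be either rational or equal to $\frac\alpha2$. Denote by $\mathcal B(\beta,\sigma,M,\pi)$ the set of $(p,f)\in\mathcal X$ such that $c_*(p)\le\beta-1/M$ and some solution in $\mathcal N(\beta,\sigma,M)$ has a crossing of type $\pi$.

A convergent sequence in $\mathcal X$ is $m$-uniform for every $m$, and $c_*$ is continuous. Hence this set is closed, by the observation before Proposition \ref{kick}. It has empty interior by that proposition. Let $\mathcal G$ be the complement of the union of these countably many sets. By Baire's theorem, $\mathcal G$ is a dense $G_\delta$ set.

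Condition \eqref{nonrad} persists after a translation, if $\beta$ is slightly decreased. By Lemmas \ref{inclass} and \ref{cross}, an equation with a non-radiating solution other than a solitary wave belongs to one of the sets $\mathcal B(\beta,\sigma,M,\pi)$. This proves Theorem \ref{thm1}.\qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{s6}

\subsection{Convergence to solitary waves}
Let $u$ be as in Theorem \ref{thm2}, and extend it by $u(0)$ for $t<0$. Fix $V>\beta$ for which \eqref{speed} holds. Let $\Omega$ be the set of pairs $(v,X)$ such that $v$ has the same $H^\sigma$ bound and modulus of continuity as $u$, $X(0)=0$ and $\beta\le\dot X\le V$. With local uniform convergence, $\Omega$ is a compact metric space. It carries the continuous flow
\[
\mathsf S_s(v,X)=\big(v(s+\cdot,X(s)+\cdot),\,X(s+\cdot)-X(s)\big).
\]
Let $\Sigma\subset\Omega$ be the closed set on which $v$ is a solitary wave with speed in $[\beta,V]$.

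\begin{lemma}\label{erg}
Let $(u_n,X_n)\in\Omega$, where $u_n$ is a spatial translate of $u$, and let $T_n\to\infty$. Every weak limit $\mathbb P$ of the measures
\[
\frac1{T_n}\int_0^{T_n}\delta_{\mathsf S_s(u_n,X_n)}\,ds
\]
is supported on $\Sigma$.
\end{lemma}

\begin{proof}
The measure $\mathbb P$ is invariant under the flow, and is supported on pairs for which $v$ solves \eqref{eq} on $\R$. The bounded Borel functions $m_R=\int_{|x|>R}v(0,x)^2dx$ decrease to $0$ pointwise. By Birkhoff's theorem, for almost every $(v,X)$ their forward and backward time averages exist and tend to $0$ as $R\to\infty$.

Fix such a pair and $0<\delta<\frac14$. For $R$ large, the times $t'$ at which
\begin{equation}\label{good}
\int_{|x-X(t')|>R}v(t')^2\le\delta
\end{equation}
fails have upper density at most $\delta$, in both directions. So for $t$ very negative there is $t'\in[(1+2\delta)t,t]$ satisfying \eqref{good}, and $X(t')\le\beta t$. By \eqref{speed} with $r=\delta|t|$,
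\[
\int_{x>\beta t+R+(2V+1)\delta|t|}v(t)^2\le C\delta+o(1)\qquad\text{as }t\to-\infty .
\]
Since $\delta$ is arbitrary, the first limit in \eqref{nonrad} holds for every speed in $(c_*,\beta)$. The second follows by symmetry. By Theorem \ref{thm1}, $v=Q(x-ct)$. If $Q\ne0$, then \eqref{good} with $\delta<\|Q\|^2$ shows that $X(t')-ct'$ is bounded along an unbounded set of times. Hence $c\in[\beta,V]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For (i), we may assume that $X(0)=0$ and $\dot X\le V$, and we extend $X$ linearly to $t<0$. By Lemma \ref{erg}, the time average of $\operatorname{dist}(\mathsf S_s(u,X),\Sigma)$ over $[0,T]$ tends to $0$. Hence this distance tends to $0$ along a set of density one.

For (ii), take $\varphi$ as in \eqref{mono}, with $c_*<\beta_1<\beta'$. Set
\[
\mathcal M(t,y)=\int\varphi u(t)^2,\qquad W_t=\{x:|u(t,x)|\ge\delta\}.
\]
The function $\mathcal M$ is Lipschitz and $\partial_y\mathcal M<0$. For $\delta$ small, \eqref{mono} gives
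\[
\partial_t\mathcal M\le V|\partial_y\mathcal M|,\qquad\partial_t\mathcal M\le\beta'|\partial_y\mathcal M|+C\int_{W_t}\varphi_xu^2 .
\]
Define $Y_\lambda(t)$ by $\mathcal M(t,Y_\lambda(t))=\lambda$. By assumption, there are $\lambda_0>0$ and $T_n\to\infty$ such that $Y_\lambda(T_n)\ge\beta T_n$ for $\lambda\in[\lambda_0,2\lambda_0]$. We have $\dot Y_\lambda\le V$. Changing variables from $\lambda$ to $y$, we also get, for almost every $t$,
\[
\int_{\operatorname{dist}(Y_\lambda(t),W_t)>R}\big(\dot Y_\lambda(t)-\beta'\big)_+\,d\lambda\lesssim R^{-\gamma/2}.
\]
Fix $R$ large. For each $n$ we can then choose $\lambda\in[\lambda_0,2\lambda_0]$ such that the times with $\operatorname{dist}(Y_\lambda(t),W_t)>R$ contribute at most $\frac12(\beta-\beta')T_n$ to $\int_0^{T_n}(\dot Y_\lambda-\beta')_+dt$. Put
\[
X_n(t)=\beta't+\max_{0\le s\le t}\big(Y_\lambda(s)-\beta's\big).
\]
Then $\beta'\le\dot X_n\le V$, $X_n(0)$ is bounded, and $X_n(T_n)\ge\beta T_n$. Almost everywhere on $\{\dot X_n>\beta'\}$ we have $X_n=Y_\lambda$ and $\dot X_n=\dot Y_\lambda$. It follows that $\operatorname{dist}(X_n(t),W_t)\le R$ on a subset of $[0,T_n]$ of measure $\gtrsim T_n$.

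Apply Lemma \ref{erg} to these paths, with $\beta'$ in place of $\beta$. The limit measure gives positive mass to the closed set $\{\max_{|x|\le R}|v(0,x)|\ge\delta\}$. Its support therefore contains a nonzero solitary wave with speed at least $\beta'$. This wave is a limit of translates of $u$ at times tending to infinity.
\end{proof}

\subsection{Negative energy solutions}
We prove Theorem \ref{thm3} by the minimal element method of Kenig and Merle \cite{KeMe}. Here $\sigma>\frac32-\alpha>\frac12+\alpha$, so $p(D)u-f(u)\in H^{1/2}$ and bounded solutions conserve $E$. Set
\[
K=\||D|^{\alpha/2}u\|^2,\qquad\mathcal V(u)=2\int\big(uf(u)-F(u)\big)-\cro{\omega'(D)u,u}.
\]
Given $\delta>0$, we take $\mathcal U$ so small that $q=p-p_0$ and $g=f-f_0$ satisfy
\[
|q|+|\xi q'|\le\delta|\xi|^\alpha,\qquad|ug(u)|+\Big|\int_0^ug\Big|\le\delta|u|^{2+2\alpha}.
\]
Then $c_*=0$. By the Gagliardo--Nirenberg inequality, $\int|u|^{2+2\alpha}\lesssim K$ when $\|u\|\le M_0$. Hence
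\begin{equation}\label{VE}
E=\tfrac12K-\tfrac13\int u^3+O(\delta K),\qquad\mathcal V=\tfrac43\int u^3-(1+\alpha)K+O(\delta K).
\end{equation}
For $\delta$ small this gives $\mathcal V=(1-\alpha+O(\delta))K-4E\ge-4E$.

\smallskip
\noindent\emph{Step 1: a compact solution.} Suppose that $u$ is global with $\|u\|_{L^\infty H^\sigma}\le M$. Choose $\theta>0$ such that $\mathcal J:=E+\theta\|\cdot\|^2$ is negative at $u_0$. Let $\mathcal C$ be the set of nonzero solutions on $\R$ with $\|v\|_{L^\infty H^\sigma}\le M$, $\|v\|\le M_0$ and $\mathcal J(v)\le0$. For a nonzero function, $\mathcal J\le0$ implies $\theta\|v\|^2\le\int F(v)\lesssim\|v\|_{L^\infty}\|v\|^2$. Thus $\|v\|_{L^\infty}\gtrsim1$, and so $\|v\|\gtrsim1$.

Let $v_n$ be a sequence in $\mathcal C$, or a sequence $u(t_n+\cdot)$ with $t_n\to\infty$. We apply the profile decomposition for translations in $H^\sigma(\R)$ (see \cite{Ge}). Along a subsequence, $v_n(0)$ is a sum of weak limits $v^j$ of its translates, placed at diverging distances, and of a remainder which is asymptotically orthogonal to them and small in $L^\infty$. Each $v^j$ is the value at $t=0$ of a solution on $\R$ with the same bounds, and
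\[
\sum_j\|v^j\|^2\le\liminf\|v_n\|^2,\qquad\sum_j\mathcal J(v^j)\le\liminf\mathcal J(v_n)\le0 .
\]
Some profile is nonzero, so some profile comes from an element of $\mathcal C$.

This shows in turn that $\mathcal C$ is nonempty, that it has an element $v$ of minimal mass, and that every sequence $v(t_n)$ has a subsequence which converges in $L^2$ after translation. So there is a function $X$ such that $\{v(t,X(t)+\cdot)\}$ is precompact in $L^2$, and hence in $H^1$. We may take $X(0)=0$. The uniform continuity of $v$ in $L^2$ gives $|X(t)|\le C(1+|t|)$.

\smallskip
\noindent\emph{Step 2: its speed.} Let $\Phi\in C_c^\infty(\R)$ be equal to $x$ on $[-1,1]$. For $|T|\ge1$, put $L=4C|T|$ and $\varphi=L\Phi(x/L)$. We have
\[
\frac d{dt}\int\varphi v^2=2\int\varphi_x\big(vf(v)-F(v)\big)+\cro{[\varphi,i\omega(D)]v,v}.
\]
In Fourier variables, the commutator has kernel
\[
-\frac1{2\pi}\,\widehat{\varphi_x}(\xi-\xi')\,\frac{\omega(\xi)-\omega(\xi')}{\xi-\xi'}.
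\]
For $|t|\le|T|$ we have $\varphi_x(X(t))=1$. After translation by $X(t)$, the factor $\widehat{\varphi_x}/2\pi$ is therefore an approximate identity. By precompactness, $\frac d{dt}\int\varphi v^2=\mathcal V(v(t))+o(1)$ as $|T|\to\infty$, uniformly for $|t|\le|T|$. Also $\int\varphi v(t)^2=X(t)\|v\|^2+o(L)$. Hence
\begin{equation}\label{virial}
\frac{X(T)}T\|v\|^2=\frac1T\int_0^T\mathcal V(v(t))\,dt+o(1)\ge4\theta\|v\|^2+o(1)\qquad\text{as }T\to\pm\infty .
\end{equation}
So $v$ satisfies \eqref{nonrad} with $\beta=2\theta$. By Theorem \ref{thm1}, $v=Q(x-ct)$.

\smallskip
\noindent\emph{Step 3: contradiction.} By \eqref{virial}, $c\|Q\|^2=\mathcal V(Q)$. Multiplying $cQ+p(D)Q=f(Q)$ by $Q$ gives
\[
c\|Q\|^2=\int Q^3-K+O(\delta K).
\]
Together with \eqref{VE}, these identities yield $\frac13\int Q^3=(\alpha+O(\delta))K$. Therefore
\[
E(Q)=\big(\tfrac12-\alpha+O(\delta)\big)K>0
\]
for $\delta$ small. This contradicts $\mathcal J(Q)\le0$ and proves Theorem \ref{thm3}.\qed

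\begin{thebibliography}{99}
\bibitem{BMW} B. Birnir, H. McKean and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{De} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983).
\bibitem{Fr} X. Friederich, \emph{Non dispersive solutions of the generalized KdV equations are typically multi-solitons}, arXiv:2007.01577.
\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.
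\bibitem{Ge} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).
\bibitem{GGSZ} O. Gomide, M. Guardia, T. Seara and C. Zeng, \emph{On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting}, Invent. Math. (2025).
\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem{KM} C. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin--Ono equation}, Rev. Mat. Iberoam. 25 (2009).
\bibitem{KMR} C. Kenig, Y. Martel and L. Robbiano, \emph{Local well-posedness and blow up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin--Ono equations}, arXiv:1006.0122.
\bibitem{KeMe} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).
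\bibitem{KS} C. Klein and J.-C. Saut, \emph{A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation}, arXiv:1401.1390.
\bibitem{Ko} A. Komech, \emph{Attractors of nonlinear Hamiltonian PDEs}, arXiv:1409.2009.
\bibitem{LM} C. Laurent and Y. Martel, \emph{Smoothness and exponential decay of $L^2$-compact solutions of the generalized KdV equations}, Comm. Partial Differential Equations 28 (2003).
\bibitem{MM1} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. 79 (2000).
\bibitem{MM2} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011).
\bibitem{MPV1} L. Molinet, D. Pilod and S. Vento, \emph{On well-posedness for some dispersive perturbations of Burgers' equation}, arXiv:1702.03191.
\bibitem{MPV2} L. Molinet, D. Pilod and S. Vento, \emph{Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation}, arXiv:2506.17801.
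\bibitem{MP} C. Mu\~noz and G. Ponce, \emph{Breathers and the dynamics of solutions to the KdV type equations}, arXiv:1803.05475.
\bibitem{RR} J. Rauch and M. Reed, \emph{Propagation of singularities for semilinear hyperbolic equations in one space variable}, Ann. of Math. 111 (1980).
\bibitem{Si} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
\end{thebibliography}

\end{document}
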